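\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title{Positive Tropicalization and Regularity of Nonnegative Parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a general regularity theorem in total positivity. Consider a projective variety with a subtraction-free chart whose logarithmic volume form has no zeros. The centers of its positive tropical points stratify it. Suppose that the homogeneous coordinates detect the strata, and that the strata satisfy two local conditions on their complex singularities. We show that each stratum then contains exactly one cell of the nonnegative part. These cells form a regular CW ball if and only if the poset of strata is the face poset of some regular CW complex. The proof uses the minimal model program and no Lie theory. We deduce regularity for generic GIT quotients of $(G/B)^n$, for every simple group $G$, and for generic torus quotients of Grassmannians. We also realize higher laminations on a disc as regular subdivisions of the Horn cone.
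\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A positive structure on a projective variety $X$ produces two spaces. One is the set of positive tropical points, which is piecewise linear. The other is the nonnegative part $X_{\geq0}$, which is compact and semialgebraic. In the basic example the two are dual. The positive tropical points of $\Gr(2,n)$, modulo the torus, are planar metric trees \cite{SS}, \cite{SW1}. The nonnegative part of $\overline{M}_{0,n}$ is the associahedron, whose faces are the shapes of those trees.

Fraser and Le \cite{FL} asked what should replace trees in higher rank. Their answer uses the higher laminations of \cite{Le} and \cite{GS1}, which are configurations in an affine building. For Grassmannians we now also have positroid subdivisions of the hypersimplex \cite{ALS}, \cite{LPW}, \cite{SW2}, a polytopal nonnegative Chow quotient \cite{ALS}, and recent work of Early and Lam on the metric geometry of positive tropical linear spaces \cite{EL}. One would like the whole picture, with its combinatorial types and its dual ball, for configurations of flags of any group. More broadly, one would like to know why such a picture should exist.

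On the side of $X_{\geq 0}$ this is the regularity problem. A CW complex is \emph{regular} if every cell has an injective characteristic map, so that closed cells are closed balls. Fomin and Shapiro \cite{FS} conjectured regularity for links of totally positive Bruhat cells, and Postnikov and Williams conjectured it for Grassmannians and partial flag varieties (see \cite{Wi}). The main evidence was that the posets of cells are face posets of regular CW complexes. Passing from the posets to the spaces was hard, and was done by Hersh \cite{He}, by Galashin, Karp and Lam \cite{GKL}, and by Bao and He \cite{BH}. The last two papers construct local product decompositions which respect total positivity, using the group.

Our main result, Theorem~\ref{main}, makes the passage from the poset to the space in general. We start with a subtraction-free birational parametrization of $X$ whose form $\bigwedge d\log t_i$ has no zeros. Each positive tropical point is a valuation, and we call its center a \emph{stratum}. We ask that the homogeneous coordinates detect the strata. We also impose two local conditions which are familiar for Schubert varieties. These two conditions concern only the complex geometry, and no compatibility with positivity is required. We prove that $X_{\geq0}$ is then a CW complex with one cell in each stratum, and that it is regular as soon as its poset allows this.

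The reason is tropical. There is a map from a polytope onto $X_{\geq0}$, due to Postnikov, Speyer and Williams \cite{PSW}. We show that its fiber over a point of a stratum $Z$ has the homotopy type of the set of tropical points with center $Z$. This set is in turn homotopy equivalent to a dual complex of log canonical places, and the method of de Fernex, Koll\'ar and Xu \cite{dFKX} collapses it to a point. The idea of deducing regularity from contractible fibers is taken from Davis, Hersh and Miller \cite{DHM}, who developed it for unipotent groups.

Our main application is to the quotients $(G/B)^n/\!\!/G$ at weights with no strictly semistable points. Their nonnegative parts are regular CW balls (Theorem~\ref{polygons}). A cell is a component of the locus where consecutive flags have prescribed relative positions $u_1,\dots,u_n$, intersected with the nonnegative part. Letting the weights vary, we find that a higher lamination is determined by a convex function on the Horn cone, whose domains of linearity are attached to such loci (Theorem~\ref{horn}). Trivalent vertices of a tree become sequences of total length $\dim G$.

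One question is left open. We do not know whether the condition on the poset in Theorem~\ref{main} is automatic. It is automatic in dimension at most four, and it holds in all our applications.

Section 2 sets up notation. Section 3 constructs charts on the strata, and Section 4 proves the contractibility statement. The main theorem is in Section 5. Sections 6 and 7 treat configurations of flags and higher laminations, and Section 8 treats the Grassmannian. The results that we quote from birational geometry are stated in the appendix as (F1)--(F5).

\section{Background}

\subsection{Positive charts and tropical points}

Let $X\subset\mathbb P^m$ be a geometrically irreducible real projective variety of dimension $d$. Let $\mathbb T$ be the torus with coordinates $t_1,\dots,t_d$. A \emph{positive chart} is a birational map
$$\phi=(f_0:\dots:f_m)\colon\mathbb T\dashrightarrow X$$
in which the $f_i$ are nonzero Laurent polynomials with nonnegative coefficients. Subtraction-free rational functions would give the same notion, after clearing denominators. The \emph{nonnegative part} $X_{\geq0}$ is the closure of $\phi(\R_{>0}^d)$ in $X(\R)$.

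A \emph{positive tropical point} is a vector $\nu\in\R^d$. We view it as the monomial valuation
$$\nu\Big(\sum c_at^a\Big)=\min\{\nu\cdot a : c_a\neq0\}$$
of the field $\C(X)$. This differs by a sign from the convention of \cite{FL}. Since $X$ is projective, $\nu$ has a center on $X$. This is an irreducible closed subvariety, which we denote by $Z(\nu)$.

\subsection{The volume form and the strata}

Put
$$\Omega=d\log t_1\wedge\dots\wedge d\log t_d .$$
On every normal birational model of $\mathbb T$, this form has at most simple poles. It has a pole along a prime divisor exactly when the valuation of that divisor is monomial.

Suppose that $X$ is normal and that $\Omega$ vanishes along no divisor of $X$. Let $D$ be its divisor of poles. Then $K_X+D\sim0$, the pair $(X,D)$ is log canonical, and its log canonical places are the primitive vectors $\nu\in\Z^d$.

We call the subvarieties $Z(\nu)$ the \emph{strata} of $X$. They are the log canonical centers together with $X=Z(0)$. By (F1) they are finite in number, and an intersection of strata is a union of strata. For a stratum $Z$, let $\partial Z$ be the union of the strata properly contained in it, and put
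$$Z^\circ=Z\setminus\partial Z,\qquad Z_{>0}=Z^\circ\cap X_{\geq0},\qquad N_Z=\{\nu\in\R^d:Z(\nu)=Z\}.$$
The \emph{open strata} $Z^\circ$ partition $X$.

\subsection{Cell complexes}

We identify a poset with its order complex. We will use the following facts.

\begin{itemize}
\item[(T1)] A regular CW complex is homeomorphic to its poset of cells. A point of a $k$-cell has a neighborhood which is the product of $\R^k$ and the open cone on the poset of strictly larger cells.
\item[(T2)] A semialgebraic surjection of compact semialgebraic sets with contractible fibers is a homotopy equivalence. So is its restriction over any open subset of the target \cite{Lac}.
\item[(T3)] If the source and target in (T2) are spheres, then the map is a limit of homeomorphisms, and its mapping cylinder is the product of a sphere and an interval. This follows from the cell-like approximation theorem; see \cite{DHM} for this form of it.
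\end{itemize}

\section{Toric models and charts on strata}

\begin{definition}\label{admissible}
A positive chart on $X$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A)] The variety $X$ is normal, and $\Omega$ vanishes along no divisor of $X$.
\item[(B)] Every stratum $Z$ is normal, and $\partial Z$ is the support of an effective Cartier divisor on $Z$.
\item[(C)] Two points of $X(\C)$ at which the same homogeneous coordinates vanish lie in the same open stratum.
\item[(D)] For every stratum $Z$ and every $x\in Z_{>0}$, the complex analytic germ of $(X,D)$ at $x$ is a product $(S,D_S)\times\C^k$ in which $Z$ is $\{\mathrm{pt}\}\times\C^k$.
\end{itemize}
\end{definition}

In this section and the next we assume only (A), (B) and (C).

Choose a smooth projective fan $\Sigma$ which refines the normal fans of the Newton polytopes of $f_0,\dots,f_m$ and of $\sum f_i$. Let $Y$ be its toric variety, with orbits $O_\sigma$. The nonnegative part $P$ of $Y$ is a manifold with corners, homeomorphic to a simple polytope. Its open faces $P_\sigma^\circ$ are the positive parts of the orbits. We write $P_\sigma$ for the closed faces.

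\begin{lemma}\label{toric}
The map $\phi$ extends to a morphism on a Zariski open set $Y'\supset P$, and $\phi(P)=X_{\geq0}$. The center $Z(\nu)$ is constant on the relative interior of each cone $\sigma$. Calling it $Z(\sigma)$, we have
$$\phi(O_\sigma\cap Y')\subset Z(\sigma)^\circ .$$
\end{lemma}

\begin{proof}
We follow \cite{PSW}. Let $x_1,\dots,x_d$ be the coordinates attached to a maximal cone. Then $f_i=x^{a_i}g_i$, where $g_i$ is a polynomial with nonnegative coefficients and $g_i(0)>0$. The sum of the $f_i$ has this form too, and no terms cancel in it. So one of the $a_i$ is coordinatewise smallest, and we may assume that it is $0$.

Let $Y'$ be the union, over all maximal cones, of the sets where no $g_i$ vanishes. It contains $P$, and $\phi$ is a morphism on it. Since $P$ is compact and $\R_{>0}^d$ is dense in it, $\phi(P)=X_{\geq0}$.

If $\nu$ is in the relative interior of $\sigma$, its center on $Y$ is $\overline{O_\sigma}$. So $Z(\nu)$ is the closure of $\phi(O_\sigma\cap Y')$. The same homogeneous coordinates vanish at all points of this image. By (C) it lies in a single open stratum, which must be $Z(\nu)^\circ$.
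\end{proof}

The strata inherit all of this structure.

\begin{lemma}\label{inherit}
For every stratum $Z$ there is a cone $\sigma$ such that $\phi\colon O_\sigma\dashrightarrow Z$ is a positive chart. This chart satisfies (A), (B) and (C), and its strata are the strata of $X$ contained in $Z$. The variety $\overline{O_\sigma}$ is a toric model for it as in Lemma~\ref{toric}. If the chart on $X$ satisfies (D), so does the chart on $Z$.
\end{lemma}

\begin{proof}
By (B), every stratum other than $X$ lies in a stratum of codimension one. By induction we may therefore assume that $Z$ is a component of $D$.

The valuation of $Z$ is a primitive vector $\nu$. The cone $\sigma$ containing $\nu$ in its relative interior is a ray, because $O_\sigma$ dominates $Z$. The function fields of $O_\sigma$ and $Z$ are both the residue field of $\nu$, so $O_\sigma\dashrightarrow Z$ is birational. It is given by those restrictions of the $x^{a_i}g_i$ which are not zero, and these have the form used in Lemma~\ref{toric}.

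The logarithmic volume form of $O_\sigma$ is the residue of $\Omega$, up to sign. By (F2) it has no zeros on $Z$, and the strata are as claimed. Conditions (B) and (C) pass to $Z$ directly. Condition (D) does too, because the log canonical centers of $(S,D_S)\times\C^k$ are products with $\C^k$.
\end{proof}

In particular, the poset of strata is graded by dimension.

\section{Tropical points with a given center}

For a stratum $Z$, put $P_Z=P\cap\phi^{-1}(Z^\circ)$ and $\Sigma_Z=\{\sigma:Z(\sigma)=Z\}$. By Lemma~\ref{toric}, the set $P_Z$ is the union of the open faces indexed by $\Sigma_Z$. Likewise $N_Z$ is the union of the open cones indexed by $\Sigma_Z$.

Any union of open cells of a regular CW complex deformation retracts onto the poset of those cells. To see this, pass to the barycentric subdivision, shrink the coordinates belonging to all other cells to zero, and renormalize. Hence
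\begin{equation}\label{duality}
P_Z\simeq\Sigma_Z\simeq N_Z .
\end{equation}
The space $N_Z$ consists of valuations, so we may compute it on any birational model.

\begin{prop}\label{contractible}
For every stratum $Z$, the spaces $N_Z$ and $P_Z$ are contractible.
\end{prop}

\begin{proof}
If $Z$ has codimension zero or one, then $N_Z$ is a point or a ray. Suppose that the codimension is at least two. We work over $\C$. Replace $X$ by an affine open set which meets $Z$ and meets only strata that contain $Z$. This does not change $N_Z$.

We first single out one divisor over $Z$. By (B) there is an effective Cartier divisor $H$ with support $D$. Every log canonical center lies in $D$, so $(X,D-\epsilon H)$ is klt for small rational $\epsilon>0$. Let $A$ be an effective Cartier divisor which contains $Z$ and no other stratum. Let $c$ be the log canonical threshold of $A$ with respect to $(X,D-\epsilon H)$.

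On a log resolution of $(X,D+A)$, the log discrepancies of $(X,D-\epsilon H+cA)$ have the form
$$a_i+\epsilon h_i-c\alpha_i .$$
Here $a_i\geq0$ is the log discrepancy for $(X,D)$, and $h_i,\alpha_i$ are the multiplicities of $H,A$. Since $A$ contains a log canonical center, some $i$ has $a_i=0$ and $\alpha_i>0$. Thus $c=O(\epsilon)$. For small $\epsilon$, the displayed number can therefore vanish only when $a_i=0$ and $\alpha_i>0$. So every log canonical place of $(X,D-\epsilon H+cA)$ has center $Z$ and is a log canonical place of $(X,D)$.

By (F4), one of these places is extracted by a morphism $\pi\colon X'\to X$. It is a $\Q$-Cartier divisor $E=\pi^{-1}(Z)$, and $(X',\Gamma)$ is plt for some $\Gamma\geq E$. Let $D'$ be the strict transform of $D$. Then
$$K_{X'}+D'+E=\pi^*(K_X+D).$$
Away from $D'$ the pair $(X',E)$ is plt. So the only log canonical place of $(X',D'+E)$ whose center is not contained in $D'$ is $E$. Let $H'$ be $\pi^*H$ with its $E$-component removed. It is an effective $\Q$-Cartier divisor with support $D'$.

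Next we describe $N_Z$ on a model. Let $g\colon(W,\Delta)\to(X',D'+E)$ be a $\Q$-factorial dlt modification. Write $\Delta=F+F'$, where $F$ is the support of $g^*E$. By (F3), the tropical points which have a center on our open set form the cone over the dual complex of $\Delta$. Such a point has center $Z$ exactly when it gives positive weight to some component of $F$. Shrinking the weights on $F'$ to zero, we see that $N_Z$ is homotopy equivalent to the dual complex of $F$.

Finally we collapse this complex. Write $g^*H'=J+J'$, with $J$ supported on $F$ and $J'$ on $F'$. By what we showed above, the support of $J$ is $F-E$ and the support of $J'$ is all of $F'$. For small rational $\delta>0$, put $\Theta=\Delta-\delta J'$. The pair $(W,\Theta)$ is dlt, and $\lfloor\Theta\rfloor=F$. Over $X'$ we have
$$K_W+\Theta\sim_\Q-\delta J'\sim_\Q\delta J .$$
The divisor $J$ is effective and $g$-exceptional. The divisor $g^*E$ is numerically trivial over $X'$ and has support $\lfloor\Theta\rfloor$. By (F5), a minimal model program over $X'$ contracts all of $F-E$, and collapses the dual complex of $F$ onto the dual complex of $E$. The latter is a point.

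Thus $N_Z$ is contractible, and so is $P_Z$ by \eqref{duality}.
\end{proof}

\section{Regularity}

\subsection{Statement of main theorem and key lemma}

\begin{theorem}\label{main}
Let $X$ be a projective variety with an admissible positive chart.
\begin{enumerate}
\item For each stratum $Z$, the set $Z_{>0}$ is a connected component of $Z^\circ(\R)$, diffeomorphic to $\R^{\dim Z}$. Its closure is $Z\cap X_{\geq0}$. These sets are the cells of a CW structure on $X_{\geq0}$.
\item All fibers of $\phi\colon P\to X_{\geq0}$ are contractible. Every closed cell is contractible, and the boundary of a $k$-cell is homotopy equivalent to $S^{k-1}$.
\item The CW structure is regular if and only if the poset of strata is the face poset of some regular CW complex. In that case $X_{\geq0}$ is a closed ball.
\item The CW structure is regular if the open interval $(Z',Z)$ is simply connected for all strata $Z'\subset Z$ with $\dim Z-\dim Z'\geq5$.
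\end{enumerate}
\end{theorem}

For instance, (4) applies whenever these intervals are open intervals in a Bruhat order, since those are spheres \cite{BW}.

Condition (D) enters through the following lemma about complex analytic germs.

\begin{lemma}\label{key}
Let $(V,D_V)=(S,D_S)\times\C^k$ be a log canonical germ of dimension $d$, all of whose log canonical centers lie in $D_V$. Let $\omega$ generate $\cO(K_V+D_V)$. Let $\psi\colon(\C^d,0)\to V$ be holomorphic, and put $L=\{x_1\cdots x_a=0\}$. Suppose that $\psi^{-1}(D_V)\subset L$ and that $\psi^*\omega$ generates the sheaf of $d$-forms with logarithmic poles on $L$. Then the composite
$$\{x_1=\dots=x_a=0\}\xrightarrow{\ \psi\ }V\longrightarrow\C^k$$
is a submersion at $0$.
\end{lemma}

\begin{proof}
Up to a unit, $\omega=\omega_S\wedge dz_1\wedge\dots\wedge dz_k$, where $\omega_S$ generates $\cO(K_S+D_S)$. On a log resolution of $(S,D_S)$, the form $\omega_S$ is logarithmic, and its poles lie over $D_S$. Logarithmic forms pull back to logarithmic forms. So $\psi^*\omega_S$ has at worst logarithmic poles on $L$ and no other poles. This holds first in codimension one, where $\psi$ lifts to the resolution, and then everywhere by Hartogs' theorem.

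The product of $\psi^*\omega_S$ with the forms $\psi^*dz_i$ generates the logarithmic $d$-forms. Hence the $\psi^*dz_i$ are linearly independent in the fiber at $0$ of the logarithmic cotangent bundle. In that fiber $dx_j=x_j\,d\log x_j$ is zero for $j\leq a$. So the $\psi^*dz_i$ remain independent on $\{x_1=\dots=x_a=0\}$.
\end{proof}

\subsection{Construction and proof}

We first identify the cells. For later use we assume (D) only where it is needed.

\begin{lemma}\label{cell}
Assume (A), (B) and (C). Let $Z$ and $\sigma$ be as in Lemma~\ref{inherit}, and assume (D) at the points of $\phi(P_\sigma^\circ)$. Then $\phi$ maps $P_\sigma^\circ$ diffeomorphically onto $Z_{>0}$, and $Z_{>0}$ is a connected component of $Z^\circ(\R)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{toric}, the preimage of $D$ in $Y'$ lies in the toric boundary. So Lemma~\ref{key} applies, and $O_\sigma\dashrightarrow Z$ is \'etale along $P_\sigma^\circ$. A birational \'etale morphism is an open immersion. Thus $P^\circ_\sigma$ maps diffeomorphically onto an open subset of $Z^\circ(\R)$.

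The proper faces of $P_\sigma$ map into $\partial Z$, since their orbits are too small to dominate $Z$. As $P_\sigma$ is compact, $\phi(P_\sigma^\circ)$ is also closed in $Z^\circ(\R)$. So it is a connected component. It is contained in $Z_{>0}=\phi(P_Z)$, which is connected by Proposition~\ref{contractible}. The two sets are therefore equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Lemma~\ref{cell} gives the first sentence. Now apply that lemma to the variety $Z$, with the chart of Lemma~\ref{inherit}. For each stratum $Z'\subset Z$, it shows that $\phi(P_\sigma)$ meets $Z'^\circ(\R)$ in a connected component. This component lies in $X_{\geq0}$, so it is $Z'_{>0}$. Hence $\phi(P_\sigma)=Z\cap X_{\geq0}$. We call this set $Z_{\geq0}$, and we put $\partial Z_{\geq0}=Z_{\geq0}\setminus Z_{>0}$. The map $P_\sigma\to Z_{\geq0}$ is a characteristic map for the cell $Z_{>0}$.

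(2) The map $P_Z\to Z_{>0}$ is proper. Its source is Whitney stratified by open faces of $P$, and by Lemma~\ref{key} it is a submersion on each of them. By Thom's first isotopy lemma it is a fiber bundle. The base is contractible by (1), and the total space is contractible by Proposition~\ref{contractible}. So the fibers are contractible.

Applying this to $Z$ in place of $X$, we see that the maps
$$P_\sigma\to Z_{\geq0}\qquad\text{and}\qquad q\colon\partial P_\sigma\to\partial Z_{\geq0}$$
have contractible fibers. They are homotopy equivalences by (T2).

(3) One direction is trivial. For the other, we induct on $k=\dim Z$. By induction, $\partial Z_{\geq0}$ is a regular CW complex. By (T1) it is homeomorphic to the poset of strata below $Z$, which is a $(k-1)$-sphere by hypothesis. The space $Z_{\geq0}$ is a closed ball with the mapping cylinder of $q$ attached along its boundary. By (T3) it is a closed ball with boundary $\partial Z_{\geq0}$.

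(4) We prove by induction on $k=\dim Z$ that $Z_{\geq0}$ is a ball with boundary $\partial Z_{\geq0}$, and that every interval $(Z',Z)$ is a sphere of dimension $k-\dim Z'-2$.

By induction, $\partial Z_{\geq0}$ is a regular CW complex. Let $x$ be one of its points. By (T2) and Alexander duality,
$$H_i(\partial Z_{\geq0},\partial Z_{\geq0}\setminus x)\cong H_i(\partial P_\sigma,\partial P_\sigma\setminus q^{-1}(x))\cong H^{k-1-i}(q^{-1}(x)).$$
This is $\Z$ for $i=k-1$ and zero otherwise. By (T1), every interval $(Z',Z)$ has the homology of a sphere of the stated dimension.

Now use descending induction on $Z'$. The link of a vertex in $(Z',Z)$ is a join of two shorter intervals, which are already known to be spheres. So $(Z',Z)$ is a closed manifold with the homology of a sphere. If its dimension is at most two, it is a sphere. Otherwise it is simply connected by hypothesis, and it is a sphere by the topological Poincar\'e conjecture.

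By (T1), $\partial Z_{\geq0}$ is now a closed manifold. By (2) it is a homotopy sphere, hence a sphere. We conclude with (T3) as in (3).
\end{proof}

\begin{cor}
Suppose that a positive chart satisfies (A) and (C), that $X$ is smooth, and that $D$ has simple normal crossings. Then $X_{\geq0}$ is a regular CW ball with one cell in each stratum.
\end{cor}

\begin{proof}
Conditions (B) and (D) are clear, and the intervals are Boolean.
\end{proof}

\begin{rmk}
Condition (D) cannot be omitted. Let $q=x^2+y^2+z^2-\frac32(xy+yz+zx)$, and for large $c$ consider
$$\big(xyz: x(q+cyz): y(q+czx): z(q+cxy)\big).$$
By P\'olya's theorem, multiplying by a power of $x+y+z$ makes all coefficients nonnegative. The image is a cubic surface with one node, $D$ is a triangle, and (A), (B), (C) hold. The real conic $q=0$ lies inside the positive orthant and is contracted to the node. So $X_{\geq0}$ is not a disc.
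\end{rmk}

\section{Configuration spaces of flags}

Let $G$ be a split, simply connected simple group with Weyl group $W$ and maximal torus $T$. Put $\B=G/B$ and $\A=G/U$, and fix $n\geq3$. The ring
$$R=\cO(\A^n)^G=\bigoplus_\lambda R_\lambda$$
is graded by $n$-tuples $\lambda$ of dominant weights. Call $\lambda$ \emph{generic} if its entries are regular, $\B^n$ has $\lambda$-semistable points, and all of them are stable. For such $\lambda$ let $\B^n_\lambda$ be the stable locus, and let
$$M_\lambda=\B^n_\lambda/G=\operatorname{Proj}\bigoplus_N R_{N\lambda}.$$
Its nonnegative part is the closure of the set of positive configurations of Fock and Goncharov \cite{FG}.

For $u\in W^n$, consider the configurations $(F_1,\dots,F_n)$ with finite stabilizer in which $(F_j,F_{j+1})$ has relative position $u_j$ for all $j$, with indices taken modulo $n$. We call an irreducible component of this locus a \emph{braid stratum} of \emph{length} $\sum\ell(u_j)$.

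\begin{theorem}\label{polygons}
For generic $\lambda$, the nonnegative part of $M_\lambda$ is a regular CW complex homeomorphic to a closed ball. It has exactly one cell for each braid stratum which meets $\B^n_\lambda$, namely its intersection with the image of that stratum. The dimension of the cell is the length of the stratum minus $\dim G$.
\end{theorem}

We prove this by checking the conditions of Definition~\ref{admissible}.

\subsection{The positive chart}

Let $\Delta_{ij}\in R$ be the invariant pairing of the $i$-th fundamental representation at $F_j$ with its dual at $F_{j+1}$. The ring $R[\Delta_{ij}^{-1}]$ is the coordinate ring of the smooth variety $\Conf_n^\times\A$ of configurations in which consecutive flags are opposite. We use two known results.

\begin{itemize}
\item The ring $R[\Delta_{ij}^{-1}]$ is an upper cluster algebra of full rank, with frozen variables $\Delta_{ij}$ and homogeneous cluster variables. It has a basis of theta functions. These are homogeneous, and they are Laurent polynomials with nonnegative coefficients in any cluster \cite{GS2}, \cite{GHKK}; see also \cite{IOS}.
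\item For a monomial valuation $\nu$ and a linear combination of theta functions, one has $\nu(\sum c_a\vartheta_a)=\min\{\nu(\vartheta_a):c_a\neq0\}$. This is the valuative independence theorem of \cite{CMMM}.
\end{itemize}

Fix a cluster, and let $\widetilde\Omega$ be the logarithmic volume form of its torus. Mutation preserves this form up to sign. The upper cluster algebra is the intersection of the Laurent rings of one cluster and its neighbors \cite{BFZ}, so every prime divisor of $\Conf_n^\times\A$ meets one of these tori. Thus $\widetilde\Omega$ is regular and nowhere zero on $\Conf_n^\times\A$.

Pull $\widetilde\Omega$ back to $\A^n$ and multiply it by the Haar form along the $G$-orbits. The result is $g\,\omega_0/\prod\Delta_{ij}$, where $\omega_0$ is the invariant volume form and $g$ is a rational function. This function has no zeros or poles away from the divisors $\Delta_{ij}=0$. The group $G$ acts freely at the general point of each of these divisors, and $\widetilde\Omega$ has at most simple poles, so $g$ is regular. Hence $g$ is a monomial in the $\Delta_{ij}$ with nonnegative exponents. It has weight zero, because $\omega_0$ and $\prod\Delta_{ij}$ both have weight $2\rho$ at each flag. So $g$ is constant.

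It follows that each divisor $\Delta_{ij}=0$ defines a monomial valuation. By valuative independence, every $R_\lambda$ has a basis of theta functions.

Let $\mathbb T$ be the quotient of the cluster torus by $T^n$. Embed $M_\lambda$ by the theta functions in $R_{N\lambda}$, for $N$ large and divisible. After dividing them by one Laurent monomial of weight $N\lambda$, we get a positive chart $\mathbb T\dashrightarrow M_\lambda$. It maps $\R^d_{>0}$ onto the positive configurations.

The sections which vanish on the center of $\nu$ are those whose valuation is not minimal. By valuative independence, they are spanned by theta functions. For large $N$, every center is thus cut out by homogeneous coordinates. Once we have checked (A), this gives (C).

\subsection{The strata}

\begin{lemma}\label{transverse}
The map
$$G^n\times\B^n\to(\B\times\B)^n,\qquad (g,F)\mapsto(g_jF_j,g_jF_{j+1})_j$$
is smooth at every point $(g,F)$ for which $F$ has finite stabilizer.
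\end{lemma}

\begin{proof}
We may take $g=1$. Identify the cotangent space of $\B$ at $F_j$ with the nilradical $\mathfrak n_j$. A covector killing the directions along $G^n$ has the form $(x_j,-x_j)_j$ with $x_j\in\mathfrak n_j\cap\mathfrak n_{j+1}$. It kills the directions along $\B^n$ only if all the $x_j$ are equal. Their common value then lies in the Lie algebra of the stabilizer, so it is zero.
\end{proof}

Let $\widehat D\subset\B^n_\lambda$ be the divisor where some two consecutive flags are not opposite. By the lemma, the pair $(\B^n_\lambda,\widehat D)$ is smoothly equivalent to a product of flag varieties with their Schubert boundaries.

Schubert varieties are normal, their boundaries support Cartier divisors, and the Schubert stratification is locally a product along each cell. The Bott--Samelson resolution is crepant for the boundary \cite[\S2.2]{BK}, so the log canonical centers of the boundary are the proper Schubert varieties. The closures of the braid strata in $\B^n_\lambda$ therefore have the same properties. By normality, different components belonging to the same $u$ have disjoint closures. So the interval between two such closures is a Bruhat interval in $W^n$.

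By Luna's slice theorem, $M_\lambda$ is locally a quotient $V/\Gamma$ of a smooth slice by a finite stabilizer. By the previous subsection, the pullback of $\Omega$ to $V$ has divisor $-\widehat D|_V$. If $\Omega$ has order $a$ along a divisor of $M_\lambda$ with ramification index $e$, its pullback has order $e(a+1)-1$. This is $0$ or $-1$, so $a$ is $0$ or $-1$. This gives (A).

By (F1), the strata of $M_\lambda$ are the images of the closures of braid strata. They are normal. A multiple of the Cartier divisor on each boundary descends to the quotient. This gives (B).

\subsection{Stabilizers}

Condition (D) holds on $V$. It could fail on $V/\Gamma$ if the stabilizer jumped along a stratum, and we must exclude this on the nonnegative part.

Let $Z$ and $\sigma$ be as in Lemma~\ref{inherit}, and let $y\in P_\sigma^\circ$. Take the slice $V$ at $\phi(y)$, and let $\widetilde Z\subset V$ be the smooth germ lying over $Z$. A monomial section of the map from the cluster torus to $\mathbb T$ gives a family of configurations over $\mathbb T$. These are stable over $\mathbb T\cap Y'$. So near $y$, away from the toric boundary, $\phi$ lifts to $V$ on an unramified finite cover.

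That cover is dominated by one of the form $x_i\mapsto x_i^e$ in the coordinates which vanish on $O_\sigma$. Since $V\to V/\Gamma$ is finite, the lift extends across the boundary by Riemann's theorem. Lemma~\ref{key} applies to it, and shows that $O_\sigma\to\widetilde Z$ is a local isomorphism at $y$. But $O_\sigma\dashrightarrow Z$ is birational. So $\widetilde Z\to Z$ is generically injective, which means that $\Gamma$ acts trivially on $\widetilde Z$.

Now choose vector fields on $V$ which are tangent to $\widehat D$ and restrict to a frame on $\widetilde Z$. Their averages over $\Gamma$ have the same two properties. Applying their flows to a $\Gamma$-stable transversal gives an equivariant product decomposition of $(V,\widehat D|_V)$. Thus (D) holds at $\phi(y)$. By Lemma~\ref{cell}, the points $\phi(y)$ exhaust $Z_{>0}$, so (D) holds everywhere.

The chart is therefore admissible, and the intervals are Bruhat intervals. Lemma~\ref{transverse} shows that the dimension of a braid stratum is its length. Theorem~\ref{polygons} now follows from Theorem~\ref{main}. \qed

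\section{Higher laminations and the Horn cone}

The \emph{Horn cone} is the cone spanned by all $\lambda$ with $R_\lambda\neq0$. It has full dimension. For a braid stratum $\mathcal S$, let $C(\mathcal S)$ be the subcone spanned by the weights of those homogeneous invariants which do not vanish identically on $\mathcal S$.

Let $\nu$ be a rational positive tropical point of $\Conf_n\A$, that is, a rational higher lamination on a disc. Define a function on the Horn cone by
$$h_\nu(\lambda)=\inf\Big\{\frac{\nu(f)}N:N\geq1,\ 0\neq f\in R_{N\lambda}\Big\}.$$

Let $\cK$ be the field of complex Puiseux series, with valuation ring $\cO_\cK$. Choose a lift $\xi\in\Conf_n\A(\cK)$ of $\nu$ whose cluster coordinates are real series with positive leading coefficients. At each rational point $x\in G(\cK)/G(\cO_\cK)$ of the building, the flags of $\xi$ reduce to a configuration $\xi_x\in\B^n(\C)$, defined up to $G$. Call $x$ a \emph{vertex} of $\xi$ if $\xi_x$ is stable for some weight. For $G=SL_2$ these are the branch points of the tree spanned by $\xi$.

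\begin{theorem}\label{horn}
The function $h_\nu$ is convex and piecewise linear, and it determines $\nu$. Its maximal domains of linearity are in bijection with the vertices of $\xi$. The domain belonging to $x$ is $C(\mathcal S_x)$, where $\mathcal S_x$ is the braid stratum containing $\xi_x$. The collection of strata $\mathcal S_x$ depends only on $\nu$. For $\nu$ outside a finite union of cones of smaller dimension, every $\mathcal S_x$ has length $\dim G$.
\end{theorem}

\begin{proof}
Measuring the decorations of $\xi$ at $x$ gives a linear function $b_x$ of the weight. For $f\in R_\lambda$ we have $\val f(\xi)\geq b_x(\lambda)$, with equality exactly when $f$ does not vanish at $\xi_x$. For a theta function, positivity gives $\val\vartheta(\xi)=\nu(\vartheta)$. So $h_\nu(\lambda)\geq b_x(\lambda)$, with equality when $\xi_x$ is $\lambda$-semistable.

No theta function vanishes at $\xi$, so $\xi$ is semistable for every weight in the Horn cone. By semistable reduction, each such weight makes some $\xi_x$ semistable. Hence the infimum defining $h_\nu$ is attained, $h_\nu=\max_xb_x$, and the set where $h_\nu=b_x$ is the cone $C_x$ of weights for which $\xi_x$ is semistable. By the Hilbert--Mumford criterion only finitely many such cones exist. Those of full dimension come from vertices. Different vertices give different cones, because stable reduction is unique.

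Let $x$ be a vertex, and choose a generic $\lambda$ in the interior of $C_x$. By Lemma~\ref{toric}, the image of $\xi_x$ in $M_\lambda$ lies in $Z_{>0}$, where $Z$ is the center of $\nu$. So $\mathcal S_x$ is the braid stratum over $Z$, and it depends only on $\nu$ and $\lambda$.

Clearly $C_x\subset C(\mathcal S_x)$. For the converse, let $\vartheta\in R_\mu$ be a theta function vanishing at $\xi_x$. Since $\lambda$ is interior to $C_x$, there are $k,N>0$ and a theta function $\vartheta'$ of weight $N\lambda-k\mu$ which does not vanish at $\xi_x$. Then $\nu(\vartheta^k\vartheta')>h_\nu(N\lambda)$, so $\vartheta^k\vartheta'$ vanishes on $Z$. As $\mathcal S_x$ is irreducible, $\vartheta$ vanishes on $\mathcal S_x$. Thus if some invariant of weight $\mu$ is nonzero on $\mathcal S_x$, some theta function of weight $\mu$ is nonzero at $\xi_x$. This proves $C_x=C(\mathcal S_x)$.

There are finitely many quotients $M_\lambda$. If $\nu$ lies in the interior of a maximal cone of the fan $\Sigma$ for each of them, then all its centers are points. The corresponding braid strata have length $\dim G$.

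Finally, consider the cluster attached to a triangulation of the $n$-gon. Each of its variables $f$ is a generalized minor involving at most three flags. The space of invariants with the weight of $f^N$ embeds in an extremal weight space of one representation, so it is spanned by $f^N$. Hence $\nu(f)$ is a value of $h_\nu$, and $h_\nu$ determines $\nu$.
\end{proof}

\begin{rmk}
For $G=SL_2$ the length of $\mathcal S_x$ is the valence of $x$, so the last assertion says that a generic tree is trivalent. In general, the theorem shows that the vertices and the relative positions seen from them are invariants of the lamination. We make no claim about the stronger conjecture of \cite{Le}, recalled in \cite{FL}, that equivalent positive configurations are isometric.
\end{rmk}

\section{The Grassmannian and its $\mathcal X$-space}

Give $\Gr(k,n)$ its Pl\"ucker embedding and the chart coming from a cluster of Pl\"ucker coordinates. All Pl\"ucker coordinates are subtraction-free in this chart. The argument of Section 6.1 shows that $\Omega$ has simple poles on the $n$ frozen divisors and no zeros, so (A) holds.

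Snider \cite{Sn} identified the standard affine patches, stratified by positroid varieties, with Kazhdan--Lusztig slices in the affine flag variety. As in Section 6.2, it follows that the strata are the positroid varieties, that (B) and (D) hold, and that the intervals are Bruhat intervals. The open positroid variety containing a point is determined by its matroid \cite{KLS}, which gives (C). So Theorem~\ref{main} gives a new proof of the regularity of $\Gr(k,n)_{\geq0}$, first proved in \cite{GKL}.

The same reasoning applies to compactifications of the $\mathcal X$-space $\Conf_n\mathbb P^{k-1}$ considered in \cite{FL}.

\begin{theorem}
Let $\lambda$ be a rational point of the hypersimplex for which every semistable point of $\Gr(k,n)$ is stable under the diagonal torus. Then the nonnegative part of the torus quotient of $\Gr(k,n)$ at $\lambda$ is a regular CW ball. It has one cell for each positroid whose polytope contains $\lambda$.
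\end{theorem}

\begin{proof}
The torus modulo scalars acts freely on the stable locus, so the quotient map is smooth. The positroid varieties which meet this locus are those whose polytope contains $\lambda$. Conditions (A), (B) and (D), and the description of the intervals, therefore descend to the quotient.

Embed the quotient by the Pl\"ucker monomials of weight $N\lambda$. At a stable point, $\lambda$ is interior to the matroid polytope. For suitable $N$, each nonzero Pl\"ucker coordinate of such a point then divides a nonzero monomial of weight $N\lambda$. So the vanishing of these monomials determines the matroid, and (C) holds. Now apply Theorem~\ref{main}.
\end{proof}

\section*{Appendix: Log canonical pairs}

We work over $\C$ and use the terminology of \cite{Ko1}. A \emph{log canonical place} of a pair is a divisor on a birational model with log discrepancy zero. A \emph{log canonical center} is the image of such a divisor. If $K_X+D$ is trivialized by a form $\Omega$, the log canonical places are the divisors along which $\Omega$ has a pole.

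\begin{itemize}
\item[(F1)] A log canonical pair has finitely many log canonical centers, and the intersection of two of them is a union of log canonical centers \cite[\S4.4]{Ko1}. The centers are compatible with smooth pullback and with finite crepant covers \cite[\S2.3]{Ko1}.

\item[(F2)] Let $(X,D)$ be log canonical, with $K_X+D$ trivialized by $\Omega$, and let $Z$ be a normal component of $D$. The residue of $\Omega$ vanishes along no divisor of $Z$. If $D_Z$ is its divisor of poles, then the log canonical centers of $(Z,D_Z)$ are those of $(X,D)$ which are properly contained in $Z$ \cite[Proposition 4.5, Corollary 4.42]{Ko1}.

\item[(F3)] A log canonical pair has a crepant $\Q$-factorial dlt modification $(W,\Delta)$, all of whose exceptional divisors have coefficient one in $\Delta$ \cite[\S1.4]{Ko1}. The quasi-monomial valuations of log discrepancy zero, with the topology of pointwise convergence, form the cone over the dual complex of $\lfloor\Delta\rfloor$ \cite{JM}, \cite{dFKX}.

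\item[(F4)] Let $(X,B)$ be an affine klt pair, and let $A$ be an effective $\Q$-Cartier divisor. Suppose that $(X,B+A)$ is log canonical with a single log canonical center $Z$, of codimension at least two. Then there is a projective birational morphism $\pi\colon X'\to X$ whose only exceptional divisor $E$ is a log canonical place of $(X,B+A)$. The divisor $-E$ is $\Q$-Cartier and $\pi$-ample, so that $E=\pi^{-1}(Z)$, and $(X',\Gamma)$ is plt for some $\Gamma\geq E$. This is tie breaking \cite[Proposition 8.7.1]{Ko2}, followed by the extraction in the proof of \cite[Lemma 1]{Xu}.

\item[(F5)] Let $(W,\Theta)$ be a $\Q$-factorial dlt pair, projective and birational over a normal variety $X'$. Suppose that $K_W+\Theta$ is $\Q$-linearly equivalent over $X'$ to an effective exceptional divisor. Then a minimal model program with scaling over $X'$ terminates and contracts that divisor \cite[Theorem 1.8]{Bi}. Suppose also that $\lfloor\Theta\rfloor$ is the support of an effective divisor which is numerically trivial over $X'$. Then the dual complex of $\lfloor\Theta\rfloor$ collapses to the dual complex of its transform on the final model \cite[Corollary 22]{dFKX}.
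\end{itemize}

\end{document}
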